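\documentclass{llncs}
\usepackage{amsmath,amssymb,url,times}

\newcommand{\qedsymb}{\hfill{\rule{2mm}{2mm}}}
\renewenvironment{proof}{\begin{trivlist} \item[\hspace{\labelsep}{\bf \noindent Proof.\/}] }{\qedsymb\end{trivlist}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\walk}{\mathrm{walk}}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\win}{\mathrm{in}}
\newcommand{\wout}{\mathrm{out}}
\newcommand{\MyFrame}[1]{\noindent \framebox[\textwidth]{ \begin{minipage}{0.97\textwidth} #1 \end{minipage}}}

\begin{document}
\title{Colored Packets in a Bounded Buffer: An $O(\log k)$-Competitive Algorithm for Every Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study a device that stores at most $k$ colored packets, transmits them in an
order of its choice, and pays for each change of color according to a metric.
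This is the sorting buffer problem, also called the reordering buffer problem.
We give a deterministic polynomial time online algorithm that is
$O(\log k)$-competitive in every metric space. Earlier bounds that are sublinear
in $k$ grow with the number of colors or with the aspect ratio, both for general
metrics and for the line. Our bound depends on neither. Together with the known
lower bound for the uniform metric, it shows that the optimal deterministic
ratio over all metric spaces is $(\log k)^{\Theta(1)}$. The proof rests on an
inequality that bounds how much a path in a metric space can bend and
accelerate, summed over all scales.
\end{abstract}

\section{Introduction}
A switch that serves several ports loses time whenever it changes the active
port. A paint shop loses time whenever it changes the color. In both cases the
loss depends on the two colors involved, and it is natural to model it by a
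metric space. To reduce the loss, the device lets packets wait and then
transmits packets of nearby colors together.

There are two standard ways to limit the waiting. The first gives each packet a
deadline. For this model Azar and Vardi~\cite{AV13} determined how the
competitive ratio depends on the metric space: when the laxity is large, it is
governed by the weight of the minimum spanning tree. The second bounds the
number of waiting packets by $k$ and asks to minimize the total transition cost.
This is the sorting buffer problem of R\"acke, Sohler and
Westermann~\cite{RSW02}. Here the role of the metric space has remained unclear.
Transmitting in order of arrival is $O(k)$-competitive. All better guarantees
for general metrics that we know of contain a term that grows with the size of
the space or with the range of its distances. It was therefore possible that in
a large enough space, even on the real line, no online algorithm improves on the
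order of arrival by more than a constant factor in the worst case. We show that
a logarithmic ratio is achievable in all metric spaces.

\subsection{Our results}
\begin{theorem} \label{thm:Main}
For every $k \geq 2$ and every metric space there is a deterministic online
algorithm for the sorting buffer problem with
$\alg(\sigma) \leq O(\log k) \cdot \opt(\sigma)$ for every sequence $\sigma$.
The hidden constant is absolute, and the running time per packet is polynomial
in $k$.
\end{theorem}
The algorithm needs no advance knowledge of the metric space, which may be
infinite. Let $n$ denote the number of points of the space and $\Delta$ its
aspect ratio. The theorem compares with the best earlier bounds known to us as
follows.
\begin{itemize}
\item For a general metric space the bounds were
$O(\log \Delta + \min\{\log n, \log k\})$ with a deterministic
algorithm~\cite{KR17} and $O(\log n \log k)$ with a randomized
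one~\cite{ER17}. We remove the dependence on $n$ and $\Delta$. (The first of
these bounds is still the smaller one when $n$ and $\Delta$ are both very small
compared to $k$.)

\item For $n$ equally spaced points on a line the bound was
$O(\log n)$~\cite{GS09}. We obtain $O(\log k)$ on the whole real line.

\item Our algorithm is also a polynomial time $O(\log k)$-approximation for the
offline problem. To the best of our knowledge, no ratio of $o(k)$ for all metric
spaces was known in that setting either.
\end{itemize}
We do not prove a matching lower bound. Deterministic algorithms have ratio
$\Omega(\sqrt{\log k / \log\log k})$ already in the uniform
metric~\cite{ACER11}.

The difficulty can be seen on the line. There, shrinking the buffer by a
constant fraction can increase the optimal cost by a factor of
$\Omega(\log n)$~\cite{BBJ18}. The analyses in \cite{ER17,KR17} remain valid
against an optimum with a somewhat larger buffer, and so no analysis of that
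kind can be independent of the space. An algorithm must sometimes keep its
buffer full of distant packets, because the server is going to pass them anyway.

As in earlier work, waiting packets accumulate credit, which we call \emph{age},
and a set of packets is served when its age pays for the trip. We also maintain
an \emph{anchor}, a point that follows the optimal server with a delay. We add
two main rules. A packet loses its age when the anchor approaches it. When the
anchor moves away from a packet, we serve all packets in a ball that contains
it, provided that this costs only a constant times the radius. Under these rules
the algorithm spends at a given scale essentially only for two reasons: the
purchase frees buffer space for a long time, or the optimal route bends or
accelerates at that scale. We show that the bends and accelerations at all
scales together amount to $O(\log k)$ times the length of the route.

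\subsection{Related work}
Colored packets with deadlines were introduced for the uniform metric in
\cite{AFGMR09}. General metric spaces were treated in \cite{AV13,AV15}.

The sorting buffer problem was introduced for the uniform metric in
\cite{RSW02}, with a ratio of $O(\log^2 k)$. For this metric the deterministic
ratio is $O(\sqrt{\log k})$~\cite{ACER11} and the randomized ratio is
$\Theta(\log\log k)$~\cite{ACER11,AR13}. For a weighted star the ratios
$O(\log k)$ and $O(\log k/\log\log k)$ were obtained in \cite{EW05} and
\cite{AR10}. The line was studied in \cite{KP06,GS09}. Englert, R\"acke and
Westermann~\cite{ERW07} gave the first polylogarithmic ratio for general
metrics, $O(\log n \log^2 k)$, using a probabilistic embedding into trees. The
works closest to ours are its improvements by Englert and R\"acke~\cite{ER17}
and by Kohler and R\"acke~\cite{KR17}.

We use several known ideas. Letting each waiting packet pay at unit rate comes
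from \cite{ERW07}, and is also the basis of \cite{ER17,KR17}. Locating the
optimal server by a majority in a window of $2k+1$ requests was used by Barman,
Chawla and Umboh~\cite{BCU12} in an offline algorithm with a larger buffer. We
find sets that can pay for their trip by the algorithm of Goemans and
Williamson~\cite{GW95}. Charging the deviation of a curve from a straight line
at all scales to its length goes back to the traveling salesman theorem of
Jones~\cite{J90}. The quantity we use for this purpose is a variant of truncated
variation~\cite{L08}.

\subsection{Structure of the paper}
Section~\ref{sec:Model} defines the problem. Section~\ref{sec:Detours} proves
the inequality on paths, and is independent of the scheduling problem.
Section~\ref{sec:Algorithm} presents the algorithm and proves
Theorem~\ref{thm:Main}. The proofs of four lemmas are given in
Appendix~\ref{app:Proofs}.

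\section{The Model} \label{sec:Model}
The colors are the points of a metric space with distance $d$. A server starts
at a given point. Packets arrive one at a time, and we identify a packet with
its color when we measure distances. A packet that has arrived and has not been
served is \emph{pending}. The server serves a pending packet by moving to it.
A schedule is feasible if the following hold.
\begin{itemize}
\item Whenever $k$ packets are pending, at least one of them is served before
the next packet arrives.
\item After the sequence ends, all pending packets are served.
\end{itemize}
The cost is the total distance traveled. We fix a sequence $\sigma$ and write
$\alg$ and $\opt$ both for the online and the optimal schedule and for their
costs.

The problem is often stated for a server that serves exactly one packet whenever
the buffer is full and makes no other moves until the sequence ends. Such a
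server can follow, online, the service order of any feasible schedule. By the
triangle inequality it pays no more, so the two versions are equivalent.

We use the following notation.
\begin{itemize}
\item $\mst(A)$ is the weight of a minimum spanning tree of $A$, and
$\walk(u,A)$ is the length of a shortest walk that starts at $u$ and visits all
of $A$. Note that $\walk(u,A) \leq d(u,u') + \walk(u',A)$ and
$\walk(u,\bigcup_i A_i) \leq 2\sum_i \walk(u,A_i)$.

\item The \emph{center} of a finite weighted set is a member that minimizes the
radius of a closed ball around it containing more than half of the weight. If a
subset of diameter $r$ has more than half of the weight, then the center is
within distance $r$ of a member of this subset. Indeed, the ball of the center
has radius at most $r$, and it must meet the subset.

\item A \emph{scale} is a number $2^i$ with $i \in \mathbb{Z}$. Logarithms are
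to base 2.
\end{itemize}

\section{Detours of a Path in a Metric Space} \label{sec:Detours}
A \emph{path} $\Gamma$ is a sequence of points $u_0,\ldots,u_N$, its
\emph{vertices}. Its \emph{edges} join consecutive vertices, and $|\Gamma|$ is
their total length. Suppose that the vertices have times
$t_0 \leq \cdots \leq t_N$, and fix a speed $v \geq 0$. The \emph{value} of an
interval $[a,b]$ of indices, $a<b$, is
$$
\val[a,b] = d(u_a,u_b) - v\,(t_b-t_a).
$$
By the triangle inequality $\val[a,c] \leq \val[a,b]+\val[b,c]$.
A \emph{system} is a possibly empty set of edge-disjoint intervals, and its
value is the sum of their values. For $\delta \geq 0$ let
$$
G_v(\delta) = \max_{\mathcal S}\ \big(\val(\mathcal S) - \delta\,|\mathcal S|\big),
$$
where the maximum is over all systems. The function $G_v$ is nonincreasing and
takes values in $[0,|\Gamma|]$. Hence, for $0<\alpha<\beta$, a sum over all
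scales $\lambda$ telescopes:
\begin{equation} \label{eq:Telescope}
\sum_{\lambda} \big(G_v(\alpha\lambda)-G_v(\beta\lambda)\big)
\leq \lceil \log(\beta/\alpha) \rceil \cdot |\Gamma| .
\end{equation}

\begin{theorem} \label{thm:Detour}
Let $H_1,H_2,\ldots$ be edge-disjoint intervals. Suppose that each $H_i$
contains a system of $n_i$ intervals whose value is at least
$\max\{0,\val(H_i)\}+g_i$, where $0 \leq g_i \leq g$. Then for every
$\delta \geq 0$,
$$
\sum_i \big(g_i-(n_i+1)\delta\big) \leq G_v(\delta)-G_v(\delta+2g).
$$
\end{theorem}
\begin{proof}
Let $\mathcal S$ attain $G_v(\delta+2g)$. Then
$\val(\mathcal S)-\delta|\mathcal S| = G_v(\delta+2g)+2g|\mathcal S|$.
At most $2|\mathcal S|$ of the intervals $H_i$ have an endpoint of a member of
$\mathcal S$ in their interior. These contribute at most $2g|\mathcal S|$ to the
left side of the claimed inequality.

We treat the other intervals $H_i$ one at a time. If $H_i$ shares no edge with
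the current system, we add the system of $H_i$ to it. Otherwise $H_i$ lies
inside one member. We replace that member by its part before $H_i$, the system
of $H_i$, and its part after $H_i$, omitting empty parts. In both cases the
value grows by at least $g_i$ and the number of intervals grows by at most
$n_i+1$. No new endpoint lies in the interior of another interval $H_{i'}$. The
final system gives the required lower bound on $G_v(\delta)$.
\end{proof}

We will use the theorem with $v>0$ to bound accelerations. With $v=0$ the times
play no role, and the theorem bounds bends. A \emph{polygon} is a subsequence of
$\Gamma$, viewed as a path. Its \emph{chord} is the distance between its first
and last vertices, and its \emph{span} is the part of $\Gamma$ between them.
A \emph{bend} is a polygon whose length is at least $6/5$ times its chord.

\begin{corollary} \label{cor:Bends}
Let $\kappa \geq 1$ be a constant and let $k \geq 2$. For each scale $\lambda$
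let $\mathcal F_\lambda$ be a finite family of bends. Each bend has a weight and
a \emph{core}, which is the part of the bend between two of its vertices.
Suppose that in each $\mathcal F_\lambda$:
\begin{enumerate}
\item Every bend has at most $\kappa k$ vertices and a span of length at most
$\kappa k^4 \lambda$.
\item Every weight is at least $\lambda/\kappa$ and at most $\kappa$ times the
length of the core.
\item Every edge of $\Gamma$ lies in the spans of at most $\kappa$ cores.
\end{enumerate}
Then the total weight of all the families is $O(\log k)\cdot|\Gamma|$.
\end{corollary}
\begin{proof}
Fix $\lambda$ and let $w$ be the total weight of $\mathcal F_\lambda$. Let $Q$
be the polygon formed by all vertices of its bends. There are at most
$\kappa w/\lambda$ bends, so $Q$ has at most $\kappa^2 k w/\lambda$ vertices.
Adding vertices does not shorten a polygon. Hence, by conditions 2 and 3, the
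part of $Q$ covered by the spans of the bends has length at least $w/\kappa^2$.

Take a minimal set of spans that covers the same edges, and sort it by left
endpoint. The spans in odd positions are edge-disjoint, and so are those in even
positions. We thus obtain edge-disjoint spans $H_i$ that cover a part of $Q$ of
length at least $w/(2\kappa^2)$. As the system of $H_i$ take the edges of $Q$
inside it, and let $g_i$ be their total length minus the chord. Since $H_i$ is
the span of a bend, $g_i$ is at least $1/6$ of this length. Therefore
$\sum_i g_i \geq w/(12\kappa^2)$, and $g_i \leq \kappa k^4\lambda$.

Put $\delta=\lambda/(48\kappa^4k)$. Then
$\sum_i (n_i+1)\delta \leq 2\delta\kappa^2kw/\lambda = w/(24\kappa^2)$.
Theorem~\ref{thm:Detour} gives
$w/(24\kappa^2) \leq G_0(\delta)-G_0(3\kappa k^4\lambda)$. We sum over $\lambda$
using (\ref{eq:Telescope}).
\end{proof}

\section{Online Algorithm for a General Metric Space} \label{sec:Algorithm}
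We make no attempt to optimize constants. Throughout, $\eta=10^{-5}$.

\subsection{The algorithm}
We divide the sequence into \emph{windows} of $2k+1$ consecutive arrivals. The
last window has at most $2k$ arrivals, and includes the service after the end of
the sequence. Window $j$ has an \emph{anchor} $z_j$. The anchor $z_1$ is the
starting point, and $z_{j+1}$ is the center of the packets that arrive in window
$j$, with equal weights. Let $\win(x)$ be the window in which packet $x$
arrives.

The algorithm keeps a clock, which runs only when the buffer is full. The
\emph{time} of an event is the value of this clock, so many events may have the
same time. Each pending packet $x$ has an \emph{age}, which grows with the
clock, and a \emph{reference distance} $\rho_x$. We write $\age(A)$ for the
total age of a set $A$, and $p$ for the position of the server.

We need a procedure $\textsc{Find}(R)$, where $R$ is a set of points. It either
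fails, or returns a nonempty set $A$ of pending packets and a forest of length
at most $\age(A)$ that connects each of them to $R$. It may fail only if
$$
\age(A) \leq 2\,\walk(u,A) \quad
\mbox{for every $u \in R$ and every set $A$ of pending packets.}
$$
One can implement it by trying all subsets. For polynomial time we use the
prize-collecting Steiner tree algorithm of \cite{GW95} (see also \cite{CRW04}).
Given a graph on a vertex set $V$ with a root, nonnegative edge costs $c$ and
nonnegative penalties $\pi$, it finds a tree $T$ containing the root such that
$$
c(T)+2\pi(V\setminus T) \leq 2c(T')+2\pi(V\setminus T')
$$
for every tree $T'$ containing the root. We apply it to the pending packets,
with $R$ contracted to the root and with $\pi=\age/2$. The guarantee becomes
$\age(T)-c(T) \geq \age(T')-2c(T')$. Taking $T'$ to be the root alone shows that
$c(T) \leq \age(T)$. We return $T$ if it contains a packet. Otherwise
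$\age(T') \leq 2c(T')$ for all $T'$, and we may fail.

The procedure $\textsc{Buy}$ starts with $R=\{p\}$. As long as
$\textsc{Find}(R)$ succeeds, it removes the returned packets from the pending
set and adds them to $R$. These packets are \emph{bought}. If their total age is
$D$, then a tree of length at most $D$ connects them to $p$. The server tours
this tree and returns to $p$, at a cost of at most $2D$. The complete algorithm
appears in Figure~\ref{alg:Main}.

\begin{figure}[htbp]
\MyFrame{
\smallskip
{\bf When a packet $x$ arrives in window $j$,} give it age 0 and set
$\rho_x=d(x,z_j)$. If the buffer is now full, let $\mu$ be the distance from $p$
to the nearest pending packet. If $\mu=0$, serve that packet. If $\mu>0$:
\begin{itemize}
\item Advance the clock by $\mu/k$. While $\textsc{Find}(\{p\})$ fails, double
the total advance made since the arrival of $x$.
\item {\bf Overflow round:} run $\textsc{Buy}$. Then move to the center of the
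bought packets, weighted by their ages.
\end{itemize}

{\bf When window $j$ has had $2k+1$ arrivals,} end it with a
\begin{itemize}
\item {\bf Closing round:} move to $z_{j+1}$ and run $\textsc{Buy}$.
\end{itemize}

{\bf Each window $j \geq 2$ begins with opening $j$,} which has three steps:
\begin{itemize}
\item {\bf Reset:} for each pending $x$ with $d(x,z_j) \leq \rho_x/(1+\eta)$,
set its age to 0 and set $\rho_x=d(x,z_j)$.

\item {\bf Stale packets:} serve, by a round trip from $z_j$, each pending $x$
with
$$
\textstyle k\cdot d(x,z_j) \leq \sum_{i=\win(x)}^{j-1} d(z_i,z_{i+1}).
$$

\item {\bf Sweep:} a pending packet $x$ is \emph{left behind} if
$d(x,z_j) \geq 4\rho_x$. For such a packet let $W(x)$ be the set of pending
packets within distance $3d(x,z_j)$ of $z_j$. Call $x$ \emph{blocked} if
$$
\mst(W(x)\cup\{z_j\}) > 12\,d(x,z_j).
$$
If some packet is left behind and is not blocked, take such a packet $x$
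farthest from $z_j$. Serve $W(x)$ by touring its spanning tree, and return to
$z_j$. We call $x$ the \emph{trigger} and $d(x,z_j)$ the \emph{radius} of the
sweep.
\end{itemize}

{\bf When the sequence ends,} tour a minimum spanning tree of $p$ and the
pending packets.
\smallskip
}
\caption{Algorithm Age-and-Sweep.} \label{alg:Main}
\end{figure}

\subsection{Analysis}
We let $\opt$ react to each arrival just after $\alg$ does, and before the
closing round if there is one. Let $q$ be the position of $\opt$. Let $\opt_j$
be the length of its route in window $j$, and let $B_j$ be the list of packets
it serves there. Note that $|B_j| \leq 3k$. We write $\wout(x)=j$ for
$x \in B_j$. Put $\opt_0=0$ and
$$
c_j = 2(\opt_{j-1}+\opt_j), \qquad \mbox{so that} \qquad \sum_j c_j \leq 4\,\opt .
$$
We compare the algorithm with the path
$$
\Gamma = (z_1,B_1,z_1,\ z_2,B_2,z_2,\ \ldots).
$$
As a vertex of $\Gamma$, $z_j$ means the first of its two copies unless we say
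otherwise. \emph{Block} $j$ is the part of $\Gamma$ from $z_j$ to $z_{j+1}$, or
to the end of $\Gamma$ for the last window. A packet $x$ is \emph{alive} from
window $\win(x)$ up to and including the later of the windows in which $\alg$
and $\opt$ serve it. Let $\ell_x$ be the total length of the blocks of these
windows.

\medskip\noindent{\bf Observations:}
\begin{enumerate}
\item \label{obs:Anchor}
Every point on the route of $\opt$ in window $j$ is within distance $c_j$ of
both $z_j$ and $z_{j+1}$. Indeed, during a complete window $j$, $\opt$ serves
more than half of its $2k+1$ arrivals. So $z_{j+1}$ is within $\opt_j$ of some
point of the route, and within $2\opt_j$ of all of it. The claim for $z_j$
follows because the route starts where the previous one ends.

\item \label{obs:Life}
Block $j$ has length at most $5c_j$, and so $|\Gamma| \leq 20\,\opt$. At most
$4k$ packets are alive in a window, and so $\sum_x \ell_x \leq 4k|\Gamma|$.

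\item \label{obs:Rho}
The number $\rho_x$ never increases. It equals the distance from $x$ to the
anchor at the last moment when the age of $x$ was set to 0. If $x$ is pending in
window $j$ after the reset step, then $\rho_x \leq (1+\eta)d(x,z_j)$.

\item \label{obs:Age}
After a round, and until the clock runs again, every pending set $A$ satisfies
$\age(A) \leq 2\,\walk(p,A)$. This holds because $\textsc{Find}(R)$ has failed
with $p \in R$, and new packets have age 0. In particular it holds with $p=z_j$
throughout opening $j$. Advancing the clock by $\mu/k$ adds at most
$\walk(p,A)$ to $\age(A)$. Doubling the advance after a failure at most doubles
the ages. Hence $\age(A) \leq 4\,\walk(p,A)$ at the start of every round.
\end{enumerate}

Let $\alpha_x$ be the age of $x$ when $\alg$ serves it. Let $X$ be the sum of
$\alpha_x$ over all bought packets. Let $F$ be the sum of the radii of all
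sweeps, and let $S$ be the sum of the distances from the anchor at which stale
packets are served. A stale packet $x$ is at distance at most $\ell_x/k$, so
$S \leq 4|\Gamma|$.

An overflow round that buys total age $D$ costs at most $3D$ and moves $p$ by at
most $D$. The server starts window $j$ at $z_j$. So the move to $z_{j+1}$ costs
at most $d(z_j,z_{j+1})$ plus the age bought in the overflow rounds of the
window. The final tour costs at most $2\,\opt$, since $\opt$ visits all of its
points. Therefore
\begin{equation} \label{eq:Cost}
\alg \leq 4X+24F+2S+|\Gamma|+2\,\opt = 4X+24F+O(\opt).
\end{equation}
Applying Observation~\ref{obs:Age} to the packets that are not bought, we also
get
\begin{equation} \label{eq:Ages}
\sum_x \alpha_x \leq X+48F+2S+4\,\opt = X+48F+O(\opt).
\end{equation}

The first lemma bounds the age that is erased from packets which $\opt$ has
already served. Let $E_x$ be the total age that $x$ loses in resets at openings
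$i>\wout(x)$.

\begin{lemma} \label{lem:Reset}
$\sum_x E_x = O(\log k)\cdot\opt$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:Reset}.
\end{proof}

Next we treat packets that are left behind. A \emph{blocking event} of scale
$\lambda$ is a triple $(x,a,b)$ with $\win(x) \leq a<b$, such that $x$ is
blocked at opening $b$ and the \emph{radius} $r=d(x,z_b)$ satisfies
$$
\lambda/2000 \leq r \leq k^2\lambda \qquad \mbox{and} \qquad
r/5 \leq d(z_a,z_b) \leq 3r .
$$
The event \emph{covers} the openings $a+1,\ldots,b$.

\begin{lemma} \label{lem:Blocked}
Suppose that for each scale we are given a family of blocking events of that
scale, which covers each opening $O(1)$ times. Then the sum of all their radii
is $O(\log k)\cdot\opt$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:Blocked}.
\end{proof}

\begin{lemma} \label{lem:Sweep}
$F=O(\log k)\cdot\opt$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:Sweep}.
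\end{proof}

It remains to bound $X$. Let $t_x$ and $t^*_x$ be the times at which $\alg$ and
$\opt$ serve $x$. A bought packet with $\alpha_x>0$ is
\begin{itemize}
\item \emph{early} if $t^*_x-t_x>400\alpha_x$,
\item \emph{late} if $t_x-t^*_x>2\alpha_x$,
\item \emph{timely} otherwise.
\end{itemize}
The \emph{class} of a timely packet $x$ is the pair
$(\tau,\lfloor 2t_x/\tau \rfloor)$, where $\tau$ is the scale with
$\tau \leq \alpha_x<2\tau$. Consider the start of a round that buys a packet of
a given class. The \emph{remainder} $A$ of the class consists of its packets
that have not been bought yet. Each of them will be bought less than $\tau/2$
time units later, with age at least $\tau$. Hence all packets of $A$ are already
pending, and their ages lie in $(\tau/2,2\tau)$. The class is \emph{spread} at
this round if
\begin{equation} \label{eq:Spread}
|A|\,\tau \leq 100\,\walk(q,A).
\end{equation}
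If a class is spread at some round that buys one of its packets, its remainder
at the first such round is called a \emph{group}. A timely packet that is in no
group is \emph{clustered}. Let $X_{\rm early}$, $X_{\rm late}$ and
$X_{\rm group}$ be the contributions to $X$ of the early packets, the late
packets and the packets in groups.

\begin{lemma} \label{lem:Group}
$X_{\rm group}=O(\log k)\cdot\opt$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:Group}.
\end{proof}

Clustered packets are near the optimal server, and they pull our server toward
it. This gives the next lemma.

\begin{lemma} \label{lem:Potential}
$X \leq 162\,(X_{\rm early}+X_{\rm late}+X_{\rm group})+400\,\opt$.
\end{lemma}
\begin{proof}
Consider a round that buys total age $D$, of which $Y$ belongs to packets that
are not clustered. Let $\phi$ and $\phi'$ be the values of $d(p,q)$ before and
after the round. Let $A_i$ be the remainders of the classes from which the round
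buys a clustered packet, let $\tau_i$ be their scales, and put
$M=\sum_i|A_i|\tau_i$. None of these classes is spread at this round. By
Observation~\ref{obs:Age},
$$
\frac M2 \leq \age\Big(\bigcup_i A_i\Big)
\leq 4\phi+8\sum_i\walk(q,A_i) \leq 4\phi+\frac{8M}{100} .
$$
Thus $M \leq 10\phi$. It follows that $D \leq Y+20\phi$, and that every
clustered packet of the round is within distance $M/100 \leq \phi/10$ of $q$.
There are three cases.
\begin{enumerate}
\item The round closes window $j$. Then $\phi' \leq c_j$, and so
$D+80(\phi'-\phi) \leq Y+80c_j$.

\item It is an overflow round with $Y \geq D/2$. Then $\phi' \leq \phi+D$, and
so $D+80(\phi'-\phi) \leq 162Y$.

\item It is an overflow round with $Y<D/2$. Then $D \leq 40\phi$. The clustered
packets have more than half of the weight and diameter at most $\phi/5$. So the
center is within $3\phi/10$ of $q$, and $D+80(\phi'-\phi) \leq 0$.
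\end{enumerate}
The distance $d(p,q)$ is initially 0. Between rounds $\alg$ makes only round
trips, so there the distance grows by at most $\opt$ in total. Summing over all
rounds gives $X \leq 162\sum Y+80\sum_j c_j+80\,\opt$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:Main}.}
The doubling in Figure~\ref{alg:Main} stops after $O(\log k)$ steps, since
$\textsc{Find}(\{p\})$ cannot fail once the advance exceeds $2\mu$. The overflow
round then buys at least one packet. Hence the schedule is feasible and the time
per packet is polynomial in $k$.

Write $y^+=\max\{y,0\}$. Each unit of time in which $x$ is pending for $\alg$
after $\opt$ has served it adds to the age of $x$. This age is either erased by
a reset or is part of $\alpha_x$. So
\begin{equation} \label{eq:Junk}
(t_x-t^*_x)^+ \leq E_x+\alpha_x .
\end{equation}
For a late packet this implies $\alpha_x<E_x$. By Lemma~\ref{lem:Reset},
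$X_{\rm late}=O(\log k)\cdot\opt$.

Whenever the clock runs, $\alg$ has exactly $k$ pending packets and $\opt$ has
at most $k$. Comparing the total waiting times gives
$\sum_x t^*_x \leq \sum_x t_x$, that is,
$\sum_x(t^*_x-t_x)^+ \leq \sum_x(t_x-t^*_x)^+$. This is the step that needs the
buffer of $\opt$ to be no larger than ours. By (\ref{eq:Junk}), (\ref{eq:Ages})
and Lemmas~\ref{lem:Reset} and~\ref{lem:Sweep},
$$
400\,X_{\rm early} \leq \sum_x(t^*_x-t_x)^+ \leq \sum_x (E_x+\alpha_x)
\leq X+O(\log k)\cdot\opt .
$$
Lemmas~\ref{lem:Group} and~\ref{lem:Potential} now give
$X \leq \frac{162}{400}X+O(\log k)\cdot\opt$. Hence $X=O(\log k)\cdot\opt$, and
the theorem follows from (\ref{eq:Cost}) and Lemma~\ref{lem:Sweep}. \qedsymb

\newpage
\appendix
\section{Proofs} \label{app:Proofs}

\subsection{Proof of Lemma \ref{lem:Reset}} \label{app:Reset}
Fix a window $j$. We show that $\sum_{x\in B_j}E_x=O(c_j\log k)$. We consider
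only packets of $B_j$ and openings $i>j$. The \emph{distance} of a reset of $x$
at opening $i$ is $d(x,z_i)$. By Observations~\ref{obs:Anchor}
and~\ref{obs:Rho}, applied at opening $j+1$, all these distances are at most
$c_j$.

By Observation~\ref{obs:Age} a reset erases at most twice its distance. The
distances of successive resets of a packet decrease by a factor of at least
$1+\eta$. Since $|B_j| \leq 3k$, the resets of distance at most $c_j/k$ erase
$O(c_j)$ in total. In particular we may assume that $c_j>0$.

For $h=0,\ldots,\lceil\log k\rceil$ put $\delta_h=2^{-h}c_j$. A reset has
\emph{level} $h$ if its distance is in $(\delta_h/2,\delta_h]$. Place each
packet of $B_j$ in $[0,c_j)$ according to the distance that $\opt$ travels in
window $j$ until it serves this packet. Cut $[0,c_j)$ into half-open intervals
of length $\delta_h/8$, the \emph{pieces} of level $h$. Pieces of different
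levels are nested or disjoint. We use two facts about a piece $\Pi$ of level
$h$.
\begin{itemize}
\item[(a)] If $z_i$ is within $2\delta_h$ of a packet of $\Pi$, then at opening
$i$ the pending packets of $\Pi$ have total age at most $5\delta_h$. This
follows from Observation~\ref{obs:Age}.

\item[(b)] Suppose that a packet $x\in\Pi$ has a reset of level $h$ at opening
$i^*$. Then for $j<i\leq i^*$ every packet of $\Pi$ is at distance more than
$3\delta_h/8$ from $z_i$. To see this, suppose that $d(x,z_i)\leq\delta_h/2$
for some $j<i<i^*$. Then $\rho_x\leq(1+\eta)\delta_h/2$ from that opening on,
which rules out a reset of level $h$. So $d(x,z_i)>\delta_h/2$, and the packets
of $\Pi$ are within $\delta_h/8$ of $x$.
\end{itemize}
For a piece $\Pi$ of level $h$ and for $\nu\in\{1,2,4,\ldots\}$, the
\emph{stage} $(\Pi,\nu)$ consists of the resets of level $h$ of packets of $\Pi$
that occur while the number of pending packets of $\Pi$ is in $[\nu,2\nu)$.

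\medskip\noindent{\bf A stage of level $h$ erases $O(\delta_h)$.}
Let $i_1$ and $i_2$ be its first and last openings, and let $t_1$ and $t_2$ be
their times. By (a) the total age in $\Pi$ at opening $i_1$ is at most
$5\delta_h$. So the stage erases at most $5\delta_h+2\nu(t_2-t_1)$, and we may
assume that $t_2>t_1$.

After opening $i_1$ every pending packet $x$ of $\Pi$ has
$\rho_x\leq(1+\eta)\cdot 9\delta_h/8\leq2\delta_h$. By (b) it has at most
$K=\lceil\log_{1+\eta}6\rceil$ resets at the openings $i_1+1,\ldots,i_2$. At
least $\nu$ packets of $\Pi$ stay pending until opening $i_2$. Cut $[t_1,t_2]$
into $2K$ equal intervals. By averaging, there is an interval in whose interior
at least $\nu/2$ of these packets have no reset. Let $t'$ be its right end.

Consider the first opening of time at least $t'$ at which some packet of $\Pi$
is reset. It comes after opening $i_1$ and not after opening $i_2$. The reset
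has distance at most $2\delta_h$, and just before the reset step our $\nu/2$
packets have age at least $(t_2-t_1)/(2K)$ each. By (a),
$\nu(t_2-t_1)\leq20K\delta_h$, as required.

\medskip\noindent{\bf Counting the stages.}
Fix $y\in[0,c_j)$ and consider the nonempty stages whose piece contains $y$. Let
$(\Pi,\nu)$ and $(\Pi',\nu')$ be two of them, of levels $h$ and $h'\geq h+2$.
Then $\Pi'\subseteq\Pi$ and $\delta_{h'}<3\delta_h/8$. By (b) all resets of the
second stage come after all resets of the first. The set of pending packets of
$B_j$ only shrinks, so $\nu'\leq\nu$.

Now list the stages of even level by increasing $h$, and for equal $h$ by
decreasing $\nu$. Along the list $\nu$ never increases, and in each step $h$
increases or $\nu$ decreases. Both take $O(\log k)$ values, so the list has
length $O(\log k)$. The same holds for odd levels. Since a piece of level $h$
has length $\delta_h/8$, integrating over $y$ shows that the sum of $\delta_h$
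over all nonempty stages is $O(c_j\log k)$. Summing over $j$ proves the lemma.
\qedsymb

\subsection{Proof of Lemma \ref{lem:Blocked}} \label{app:Blocked}
Let $(x,a,b)$ be an event of scale $\lambda$ and radius $r$. Its
\emph{witnesses} are the packets of $W(x)$ at opening $b$. There are at most $k$
of them, they include $x$, and they are all alive in window $b$. We distinguish
two cases.

\medskip\noindent{\bf Case 1: some witness $y$ has $\ell_y\geq k^4\lambda$.}
We charge $r$ to $y$. Fix $y$ and $\lambda$. Since $y$ was not stale at opening
$b$,
$$
\sum_{i=\win(y)}^{b-1}d(z_i,z_{i+1})<k\cdot d(y,z_b)\leq3k^3\lambda .
$$
This holds in particular for the largest $b$ among the events charged to $y$.
Each event has $r\leq5d(z_a,z_b)$, and each opening is covered $O(1)$ times. So
the events with $a\geq\win(y)$ have total radius $O(k^3\lambda)$. The events
with $a<\win(y)$ all cover opening $\win(y)$. There are $O(1)$ of them, each of
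radius at most $k^2\lambda$. Summing over the scales $\lambda\leq\ell_y/k^4$, we
see that $y$ is charged $O(\ell_y/k)$. By Observation~\ref{obs:Life} the total
is $O(\opt)$.

\medskip\noindent{\bf Case 2: every witness $y$ has $\ell_y<k^4\lambda$.}
Take the polygon of $\Gamma$ whose vertices are $z_a$, $z_b$ and the witnesses.
The packet $x$ is alive in the windows $a,\ldots,b$, and each witness $y$ is
alive in both window $b$ and window $\wout(y)$. So every vertex is within
$k^4\lambda$ of $z_b$ along $\Gamma$, and the span has length at most
$2k^4\lambda$.

All vertices are within distance $3r$ of $z_b$, so the chord is at most $6r$.
Since $x$ is blocked, the length of the polygon is at least
$\mst(W(x)\cup\{z_b\})>12r$. Thus the polygon is a bend. We give it weight $r$,
and its core is the part from $z_a$ to $z_b$. The core has length at least
$r/5$, and the spans of the cores of one scale cover each edge $O(1)$ times. By
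Corollary~\ref{cor:Bends} the total radius is $O(\log k)\cdot|\Gamma|$. \qedsymb

\subsection{Proof of Lemma \ref{lem:Sweep}} \label{app:Sweep}
Consider a sweep at opening $b$, with trigger $x$ and radius $r$. We have $r>0$
because $x$ is not stale. The scale $\lambda$ of the sweep is given by
$\lambda\leq r<2\lambda$. Let $a_0<b$ be the window in which $\rho_x$ was last
set. Then $d(x,z_{a_0})=\rho_x\leq r/4$, and so $d(z_{a_0},z_b)\geq3r/4$. Let
$a$ be the largest index below $b$ with $d(z_a,z_b)\geq r/2$. Then $a\geq a_0$.

For $a<i<b$ we have $d(x,z_i)<3r/2$. A sweep of the same scale at opening $i$
has radius more than $r/2$, so it would have served $x$. Hence there is no such
sweep. It follows that the ranges $\{a+1,\ldots,b\}$ of the sweeps of one scale
are disjoint. We assign each sweep to the first case that applies.
\begin{enumerate}
\item $\ell_x\geq kr$. We charge $r\leq\ell_x/k$ to $x$. A packet triggers at
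most one sweep, so the total is at most $4|\Gamma|$.

\item $d(z_i,z_{i+1})\geq r/4$ for some $a\leq i<b$. We charge $r$ to this edge.
An edge is charged at most once for each scale, and only for scales of at most
four times its length. The total is $O(|\Gamma|)$. In the remaining cases
$d(z_a,z_b)<3r/4$ and $d(z_{b-1},z_b)<r/4$.

\item $\wout(x)\geq b$. The polygon with vertices $z_{a_0},z_a,z_b,x$ has length
at least $r$ and chord at most $r/4$. So it is a bend.

\item $j=\wout(x)<b$ and $d(x,z_j)\geq r/8$. Take the polygon whose vertices are
$z_a$, $z_b$, $x$ and both copies of $z_j$. It starts at $z_{\min\{a,j\}}$ and
ends at $z_b$, so its chord is at most $r+d(x,z_j)\leq9d(x,z_j)$. Its length
exceeds the chord by at least $2d(x,z_j)$. So it is a bend.

\item $j=\wout(x)<b$ and $d(x,z_j)<r/8$. Put $r'=d(x,z_{b-1})$. Then
$3r/4<r'<5r/4$, and therefore $j<b-1$. By Observation~\ref{obs:Rho}, at opening
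$b-1$ we have $4\rho_x\leq(1+\eta)r/2<r'$, so $x$ is left behind there. A packet
that is left behind and is not blocked is served by the sweep of the same
opening. Hence $x$ is blocked at opening $b-1$. Since $r/4<d(z_a,z_{b-1})<r$,
the triple $(x,a,b-1)$ is a blocking event of scale $\lambda$.
\end{enumerate}
In Cases 3 and 4 the packet $x$ is alive throughout the span of the bend, so the
span has length at most $\ell_x<2k\lambda$. We give the bend weight $r$, and its
core is the part from $z_a$ to $z_b$. Corollary~\ref{cor:Bends} bounds the total
radius in these cases by $O(\log k)\cdot|\Gamma|$. Lemma~\ref{lem:Blocked}
bounds the total radius in Case 5. \qedsymb

\subsection{Proof of Lemma \ref{lem:Group}} \label{app:Group}
Consider a group $A$ of scale $\tau$, formed at the start of a round at time $t$
in window $b$. Put $m=|A|\tau$, so that $\tau\leq m\leq k\tau$. The group
contributes at most $2m$ to $X$. Hence it suffices to bound the sum of $m$ over
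all groups.

Let $I=[t-1000\tau,\,t+1000\tau]$. The packets of $A$ are timely, so
$t^*_x\in I$ for all $x\in A$. Different groups of scale $\tau$ have different
values of $\lfloor2t/\tau\rfloor$. Therefore:
\begin{quote}
$(*)$ The groups of one scale can be divided into $O(1)$ families, in each of
which the intervals $I$ are pairwise disjoint.
\end{quote}
We say that window $b$ and the windows $\wout(x)$, $x\in A$, are
\emph{involved}. If $j_1<j_2$ are involved, then the openings
$j_1+1,\ldots,j_2$ have their times in $I$. Put $\varepsilon=\eta/2000$. We
assign each group to the first case that applies.

\medskip\noindent{\bf Case 1: only window $b$ is involved.}
The point $q$ and the packets of $A$ lie on the stretch that $\opt$ travels in
window $b$ at times in $I$. By (\ref{eq:Spread}), $m$ is at most 200 times the
length of this stretch. By $(*)$, such groups of one scale in window $b$
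contribute $O(\opt_b)$. Only scales $\tau\leq200\,\opt_b$ occur. The groups are
disjoint subsets of $B_b$, so all scales $\tau\leq\opt_b/k$ together contribute
at most $3\,\opt_b$. There are $O(\log k)$ other scales. The total over all
windows is $O(\log k)\cdot\opt$.

\medskip\noindent{\bf Case 2: the sum of $c_j$ over the involved windows
exceeds $\varepsilon m$.}
At most $2|A|$ windows are involved. Those with $c_j\leq\varepsilon\tau/4$
contribute at most $\varepsilon m/2$ to the sum. We charge $\min\{c_j,k\tau\}$
to each of the others. Since $k\tau\geq m$, the charges add up to at least
$\varepsilon m/2$. At least two windows are involved, so each involved window
begins or ends at a time in $I$. By $(*)$ a window is charged $O(1)$ times for
each scale. Finally,
$$
\sum_{\tau<4c_j/\varepsilon}\min\{c_j,k\tau\}=O(c_j\log k).
$$
The total is again $O(\log k)\cdot\opt$.

\medskip\noindent{\bf Case 3: some $x\in A$ has $\ell_x\geq k^2\tau$.}
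We charge $m\leq\ell_x/k$ to $x$. The groups are disjoint, so the total is at
most $4|\Gamma|$.

\medskip
In the remaining cases let $x$ be a packet of $A$ farthest from $z_b$, and put
$r=d(x,z_b)$. Since $x$ is alive in the windows $b$ and $\wout(x)$, we have
$r\leq\ell_x<k^2\tau$.

\medskip\noindent{\bf Case 4: $r\leq m/2000$.}
Let $Z$ be the polygon formed by the anchors of the involved windows. We can
visit $A$ from $q$ by going to $z_b$, traversing $Z$ at most twice, and making a
round trip through $B_j$ from each involved anchor $z_j$. By
Observation~\ref{obs:Anchor} the first move costs at most $c_b$ and each round
trip costs at most $3c_j$. Hence
$$
m/100\leq\walk(q,A)\leq2|Z|+4\varepsilon m,
$$
which gives $|Z|\geq m/250$. On the other hand, each vertex of $Z$ is within
distance $r+\varepsilon m\leq m/1000$ of $z_b$, so the chord is at most $m/500$.
Thus $Z$ is a bend. It has at most $k+1$ vertices. Since Case 3 does not apply,
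its span has length at most $2k^2\tau$. We give it weight $m$ and take all of it
as the core. By $(*)$ the spans of one scale cover each edge $O(1)$ times.
Corollary~\ref{cor:Bends} bounds the total by $O(\log k)\cdot|\Gamma|$.

\medskip
From now on $m<2000r$. Let $j=\wout(x)$. Then
\begin{equation} \label{eq:Near}
d(x,z_j)\leq c_j\leq\varepsilon m<\eta r,
\end{equation}
and in particular $j\neq b$.

\medskip\noindent{\bf Case 5: $j<b$.}
By (\ref{eq:Near}) and Observation~\ref{obs:Rho}, $\rho_x\leq2\eta r$ from the
end of window $j$ on. So $x$ is left behind at opening $b$. It is still pending
after that opening, so it was blocked. Also
$(1-\eta)r\leq d(z_j,z_b)\leq(1+\eta)r$. Hence $(x,j,b)$ is a blocking event of
scale $\tau$. The openings it covers have their times in $I$. By $(*)$ and
Lemma~\ref{lem:Blocked}, the sum of $r$, and hence of $m$, over these groups is
$O(\log k)\cdot\opt$.

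\medskip\noindent{\bf Case 6: $j>b$.}
Here the anchor has hardly approached $x$ for time $\tau/2$, and then it reaches
$x$ within time $1000\tau$. We bound such accelerations by
Theorem~\ref{thm:Detour}. List all events of the two schedules in order, each
with the current anchor and its time. This is a path with times, of length at
most $|\Gamma|$. In this case $G_v$ refers to this path.

Let $v$ be the scale with $2000v\tau\leq r<4000v\tau$. Since
$\tau/2000<r<k^2\tau$, there are $O(\log k)$ possible values of $v$. Consider
three events:
\begin{itemize}
\item $e_1$ is the last moment before the round at which the age of $x$ was set
to 0. Its time is in $(t-2\tau,\,t-\tau/2)$. By Observation~\ref{obs:Rho} its
anchor $z_a$ satisfies $d(x,z_a)\leq(1+\eta)r$.
\item $e_2$ is the start of the round, with time $t$ and anchor $z_b$.
\item $e_3$ is the service of $x$ by $\opt$, with time in $[t,t+1000\tau]$ and
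anchor $z_j$.
\end{itemize}
By (\ref{eq:Near}), $d(z_b,z_j)\geq(1-\eta)r$ and $d(z_a,z_j)\leq(1+2\eta)r$.
Therefore, at speed $v$,
\begin{align*}
\val[e_2,e_3] &\geq (1-\eta)r-1000v\tau \geq v\tau/4,\\
\val[e_2,e_3]-\val[e_1,e_3] &\geq v\tau/2-3\eta r \geq v\tau/4 .
\end{align*}
So the interval $H=[e_1,e_3]$ contains a system of one interval whose value is
at least $\max\{0,\val(H)\}+v\tau/4$.

Fix $v$, $\tau$ and one of the families in $(*)$. The intervals $H$ of its
groups are disjoint, since all their times lie in the respective intervals $I$.
We apply Theorem~\ref{thm:Detour} with $g_i=g=v\tau/4$, $n_i=1$ and
$\delta=v\tau/16$. It shows that the number of these groups, multiplied by
$v\tau/8$, is at most $G_v(v\tau/16)-G_v(v\tau)$. Each of them has
$m<2000r=O(v\tau)$. By (\ref{eq:Telescope}), the groups with a given $v$
contribute $O(|\Gamma|)$ over all scales $\tau$. Summing over $v$ gives
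$O(\log k)\cdot|\Gamma|$.

\medskip
Since $|\Gamma|\leq20\,\opt$, each of the six cases contributes
$O(\log k)\cdot\opt$, and the lemma follows. \qedsymb

\end{document}
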